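\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,parskip,a4wide}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\K{\mathbb K}\def\F{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Prin}{\operatorname{Prin}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}

\begin{document}

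\title{Seidel's morphism of circle actions from their fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McDuff and Tolman found the leading term of the Seidel element of a Hamiltonian circle action, and Anjos and Leclercq summed the remaining terms on NEF toric 4--manifolds. We compute all the terms for an arbitrary algebraic circle action on a projective manifold, in any dimension and with no positivity assumption. The answer comes from an explicit sum over chains of fixed components, which also gives the big quantum homology ring. When the fixed points are isolated it involves only classical data. We then show, on any closed symplectic manifold, that the logarithm of the Seidel element turns the equivariant parameter into a bulk deformation. As a consequence, every closed symplectic manifold carrying a Hamiltonian circle action with isolated fixed points has generically semisimple quantum homology.
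\end{abstract}

\maketitle

\section{Introduction}

To a loop of Hamiltonian diffeomorphisms of a closed symplectic manifold $(M,\omega)$, Seidel \cite{Sei} and Lalonde, McDuff, and Polterovich \cite{LMP} associate an invertible quantum homology class. The basic loops are the circle actions $\Lambda$. The classical topology of $M$ is then governed by the fixed points, and one would like to know to what extent this holds for the Seidel element $S(\Lambda)$ and for the quantum product.

McDuff and Tolman \cite{MT} showed that $S(\Lambda)$ starts with the class of the maximum of the moment map when this maximum is semifree. In general infinitely many terms follow. Anjos and Leclercq \cite{AL} summed them on NEF toric 4--manifolds, obtaining formulas which can be read from the moment polygon, and deduced the quantum homology of these manifolds.

In this paper we compute all the terms for every algebraic circle action on a projective manifold. No larger torus is needed, the invariant curves may come in families, and the first Chern class is arbitrary. We also prove, in the symplectic category, that the generic quantum homology splits according to the components of the fixed point set.

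To state the formula in its simplest form, consider (see Sections \ref{sec:background} and \ref{sec:data} for details):
\begin{itemize}
\item a projective manifold $M$ with an algebraic $\C^*$--action having finitely many fixed points, and a K\"ahler form for which the unit circle $\Lambda$ has moment map $\Phi$,
\item the weights $w_j(p)$ at each fixed point $p$, with signs such that they are positive at the maximum of $\Phi$,
\item for each rational $r\neq0$, the submanifold $M_r$ fixed by $e^{2\pi ir}$, and the descending cell $W^r_p\subset M_r$ of the function $r\Phi$ at $p$.
\end{itemize}
The localization formula for the closure of $W_p^r$ defines rational numbers $c^r_{pq}$, for the fixed points $q$ with $r\Phi(q)<r\Phi(p)$: the integral of an equivariant class $\alpha$ over this closure is a fixed multiple of $\alpha|_p-\sum_qc^r_{pq}\,\alpha|_q$. Let $\lambda$ be the equivariant parameter and $t$ the Novikov variable. Introduce variables $z$ and $u_p$, and put
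\[
G_{p,r}=\prod_j\frac{\prod_{0<k\le rw_j(p)}(w_j(p)\lambda+kz)}{\prod_{rw_j(p)<k\le0}(w_j(p)\lambda+kz)},\qquad
E^r_{pq}=c^r_{pq}\;t^{-r(\Phi(p)-\Phi(q))}\,e^{(u_q-u_p)/z}\,\frac{G_{q,r}}{G_{p,r}},
\]
where $k$ runs over integers. Denoting by $\Prin_r$ the principal part at $z=-\lambda/r$, we sum over all chains of fixed points starting at $p$:
\begin{equation}\label{eq:chains}
R_p=1+\sum_{\ell\ge1}\ \sum_{r_1,p_1,\dots,r_\ell,p_\ell}
\Prin_{r_1}\Big[E^{r_1}_{pp_1}\Prin_{r_2}\big[E^{r_2}_{p_1p_2}\cdots\Prin_{r_\ell}[E^{r_\ell}_{p_{\ell-1}p_\ell}]\cdots\big]\Big].
\end{equation}
Finitely many chains contribute to each power of $t$.

\noindent\textbf{Theorem \ref{theo:seidel}} (case of isolated fixed points)\textbf{.}
\textit{Relate the variables $u_p$ to the bulk parameter $\tau$ by
\[
\tau|_p=u_p+\lim_{z\to\infty}z\,(R_p-1).
\]
Then the classes $\partial\tau/\partial u_p$ form a basis of orthogonal idempotents for the big equivariant quantum product, and the big equivariant Seidel element is
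\[
S=\sum_p\ t^{\Phi(p)}\ \prod_j\big(w_j(p)\lambda\big)^{w_j(p)}\ \exp\Big(-\frac{\partial u_p}{\partial\lambda}\Big)\ \frac{\partial\tau}{\partial u_p}.
\]
Its coefficients are polynomial in $\lambda$, and $S(\Lambda)$ is its value at $\tau=0$, $\lambda=0$.}

Theorems \ref{theo:main} and \ref{theo:seidel} treat fixed components of any dimension. The only further input is then the genus zero Gromov--Witten theory of these components.

The second result concerns the ordinary, non-equivariant, quantum homology and needs no complex structure.

\noindent\textbf{Theorem \ref{theo:split}.}
\textit{Let $(M,\omega)$ be a closed connected symplectic manifold with a Hamiltonian circle action. For a generic bulk parameter, the even quantum cohomology of $M$ is a product of algebras $A_F$, indexed by the fixed components $F$, with $\dim A_F=\dim H^{\mathrm{ev}}(F)$. In particular it is semisimple if the fixed points are isolated.}

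\subsection*{Interest of the approach}

For toric manifolds, Seidel elements are described through mirror symmetry by Gonz\'alez and Iritani \cite{GI} and Chan, Lau, Leung, and Tseng \cite{CLLT} in the NEF case, and by Iritani \cite{IriShift} in general. Gonz\'alez \cite{Gon} treated semifree actions with isolated fixed points. When a torus acts with isolated fixed points \emph{and} isolated one-dimensional orbits, Givental \cite{Giv96,Giv98} computes the genus zero theory by a recursion on the poles of its generating function, and \eqref{eq:chains} is modeled on his formulas. Brown \cite{Brown} and Fan and Lee \cite{FL} extended this recursion to certain fibrations.

For a single circle the orbits move in families and break, and the poles have higher order. Musta\c t\u a and Musta\c t\u a \cite{MM} described the resulting fixed loci in the spaces of stable maps by variation of GIT, and so reduced the invariants of $M$ to those of the fixed components together with integrals over these loci. Our formula does not require a description of these loci. We argue as follows.
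\begin{enumerate}
\item We perform the clutching construction with a \emph{fractional} power $\Lambda^r$ of the loop, over a sphere with one orbifold point. Counting sections shows that the poles at $z=-\lambda/r$ cancel after integration over $M_r$, see Theorem \ref{theo:poles}. This is the main new ingredient.
\item Morse theory on $M_r$ turns this cancellation into a recursion for the whole principal part, see Section \ref{sec:proofmain}. The pole at $z=0$ is handled as in \cite{Giv98,Brown}.
\item We recover the Seidel element from the shift operators of Okounkov and Pandharipande \cite{OP}, Braverman, Maulik, and Okounkov \cite{BMO}, and Iritani \cite{IriShift}.
\end{enumerate}
For integral $r$, step (1) is a consequence of the theory of shift operators. Orbifold graph spaces appear in \cite{CCK}, and a cancellation of poles of a similar kind was found by Aganagic and Okounkov \cite{AO} for quasimaps to Nakajima varieties.

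The proof of Theorem \ref{theo:split} is independent of these steps. We view $\log S$ as a vector field on the space of bulk parameters and show that $\partial_\lambda+\log S$ preserves the quantum product. Thus the value $\lambda=0$ is not special, and the splitting given by localization for $\lambda\ne0$ persists. This was suggested by Teleman's picture \cite{Tel14} in which $\lambda$ and $\log S$ are conjugate variables.

\subsection*{Applications in terms of quantum homology}

Generic semisimplicity was proved for toric manifolds by Iritani \cite{Iri07}, see also Usher \cite{Usher}. For rational homogeneous spaces it is the subject of a folklore conjecture, see Perrin and Smirnov \cite{PS}. For projective manifolds another route is offered by Iritani's blow-up theorem \cite{IriBl} combined with the Grothendieck ring of varieties, in the spirit of \cite{KKPY}, and we claim no priority for semisimplicity in that case. Theorem \ref{theo:split} uses no birational geometry. It applies equally to all coadjoint orbits and to actions with no invariant K\"ahler structure, such as those of Tolman \cite{Tol}. It also produces a Calabi quasimorphism as soon as \emph{one} fixed point is isolated, see Corollary \ref{coro:qm}.

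As a test of the formula we treat the Mukai--Umemura threefold, whose circle action has four fixed points and extends to no larger torus. From the weights alone we find that its lines sweep out twice the anticanonical class and that six conics pass through a general point.

\subsection*{Extensions}

We prove Theorems \ref{theo:main} and \ref{theo:seidel} only for projective manifolds, because we use virtual localization for an orbifold target. We expect them to hold for all Hamiltonian circle actions. Our formulas are series in $t$, and we do not address the question of when they sum to rational functions as in \cite{AL}.

\subsection*{Organization of the paper}

Section \ref{sec:background} fixes conventions and recalls what we use from Gromov--Witten theory. Section \ref{sec:data} builds the series out of the fixed point data. The formula is stated and proved in Section \ref{sec:projective}, and the splitting theorem in Section \ref{sec:symplectic}. Section \ref{sec:applications} contains the applications and examples.

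\section{Circle actions and quantum homology}\label{sec:background}

\subsection{Circle actions: the symplectic viewpoint}

We pass from homology to cohomology by Poincar\'e duality, and $H(\cdot)$ always denotes the \emph{even} part of rational cohomology. Let $\Lambda$ be a non-trivial Hamiltonian action of $T=S^1$ on a closed connected symplectic manifold $(M,\omega)$. We write $H_T(\mathrm{pt})=\Q[\lambda]$ and $\K=\Q(\lambda)$. By \cite{Kir}, $H_T(M)$ is a free $\Q[\lambda]$--module on which $(\alpha,\beta)=\int_M\alpha\beta$ is a perfect pairing. We fix a homogeneous basis $\phi_0=1,\phi_1,\dots,\phi_N$. Restriction to the fixed components $F$ identifies $H_T(M)\otimes_{\Q[\lambda]}\K$ with $\bigoplus_FH(F)\otimes\K$.

The equivariant Chern roots of the normal bundle $N_F$ are written $\rho_j+w_j\lambda$, where the non-zero integers $w_j$ are the weights. We choose the sign of the mean-normalized moment map $\Phi$ so that $[\omega]$ has an equivariant extension $\tilde\omega$ with $\tilde\omega|_F=[\omega|_F]+\Phi(F)\lambda$. Then $\Phi$ decreases in the directions of positive weight, so our weights are the negatives of those of \cite{MT}.

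\subsection{Big equivariant quantum cohomology}

Fix a submonoid $\mathcal G\subset\R_{\ge0}$ which meets each bounded set in a finite set and contains all the exponents met below. This is possible by Gromov compactness. For a ring $A$, let $\cO_A$ be the ring of formal series with coefficients in $A$ in the monomials $t^{-\kappa}$, $\kappa\in\mathcal G$, and in variables $\tau^0,\dots,\tau^N$. When $A$ is a field this is a complete local domain. We denote the maximal ideal of $\cO_\K$ by $\fm$. We omit the grading variable $q$ of \cite{MT,AL}, which can be restored from degrees.

Put $\tau=\sum_i\tau^i\phi_i$ and $\partial_i=\partial/\partial\tau^i$. We collect the equivariant genus zero Gromov--Witten invariants in the series
\[
\dl\alpha_1,\dots,\alpha_k\dr=\sum_{d,n}\frac{t^{-\omega(d)}}{n!}\langle\alpha_1,\dots,\alpha_k,\tau,\dots,\tau\rangle_{0,k+n,d},
\]
where unstable terms are omitted. The big equivariant quantum product on $\cA=H_T(M)\otimes_{\Q[\lambda]}\cO_{\Q[\lambda]}$ is defined by $(\alpha*\beta,\gamma)=\dl\alpha,\beta,\gamma\dr$. The ordinary big quantum cohomology is the $\cO_\Q$--algebra $\cA/\lambda\cA$.

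\subsection{The clutching construction}\label{sec:clutching}

Let $M_\Lambda\to S^2$ be the quotient of $M\times S^3$ by $g\cdot(x,v)=(g^{-1}x,gv)$, with $T$ acting on the first factor. If $h$ is the pull-back of the positive generator of $H^2(S^2)$, then $H_T(M_\Lambda)$ is obtained from $H_T(M)$ by the base change
\begin{equation}\label{eq:basechange}
\Q[\lambda]\to\Q[\lambda,h]/(h^2),\qquad\lambda\mapsto\lambda-h.
\end{equation}
We denote by $\hat\alpha$ the image of $\alpha$, and by $\hat\omega$ that of $\tilde\omega$. The push-forward of $\alpha$ from a fiber is $h\hat\alpha$.

We form the big equivariant quantum product of $M_\Lambda$ at $\hat\tau$, giving a curve class $\sigma$ the weight $y^{h(\sigma)}t^{-\hat\omega(\sigma)}$. It has the form $*_0+y*_1+O(y^2)$. Let $\dl\cdots\dr_{\mathrm{sec}}$ be the coefficient of $y$ in the correlators, that is, the sum over section classes. The \emph{big equivariant Seidel element} is defined by
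\[
(S,\alpha)=\dl h\hat\alpha\dr_{\mathrm{sec}}.
\]
Up to a power of $t$ it belongs to $\cA$, and its value at $\tau=0$, $\lambda=0$ is the element $S(\Lambda)$ of \cite{MT,AL}.

We use the following standard facts. See \cite{Giv96,IriShift} for the projective case, and \cite{LMP,McD00,Hir} for the symplectic case. The third one is the naturality of fiberwise Gromov--Witten invariants under pull-back.

\begin{prop}\label{prop:axioms}\leavevmode
\begin{itemize}
\item[]\textbf{(Associativity)} The products above are commutative and associative, with unit $1$.
\item[]\textbf{(Divisor)} $\dl h,\alpha_1,\dots,\alpha_k\dr_{\mathrm{sec}}=\dl\alpha_1,\dots,\alpha_k\dr_{\mathrm{sec}}$.
\item[]\textbf{(Fiber classes)} The product $*_0$ is obtained from $*$ by the base change \eqref{eq:basechange}.
\item[]\textbf{(Invertibility)} $S(\Lambda)$ is invertible in small quantum cohomology over the Novikov field.
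\end{itemize}
\end{prop}

\subsection{Circle actions: the algebraic viewpoint}\label{sec:algebraic}

We say that we are \emph{in the projective case} if $M$ is a smooth complex projective variety, $\omega$ is K\"ahler, and $\Lambda$ is the restriction of an algebraic $\C^*$--action. We then also write $T$ for $\C^*$. The \emph{fundamental solution} $L$ is defined by
\begin{equation}\label{eq:L}
(L\alpha,\beta)=(\alpha,\beta)+\Big\langle\!\!\Big\langle\alpha,\frac{\beta}{z-\psi}\Big\rangle\!\!\Big\rangle,
\end{equation}
where $\psi$ is the cotangent line class. It satisfies \cite{Giv96}
\begin{equation}\label{eq:ode}
z\,\partial_iL=L\circ(\phi_i*),\qquad L1=1+\tau/z+O(z^{-2}).
\end{equation}
On each fixed component of a space of stable maps, $\psi$ is a rational multiple of $\lambda$ plus a nilpotent class. By virtual localization \cite{GP}, the coefficients of $(L\alpha)|_F$ therefore lie in $H(F)\otimes\K(z)$. Their poles are among $z=0$ and $z=-\lambda/r$, $r\in\Q^*$, and $(L\alpha)|_F\to\alpha|_F$ as $z\to\infty$. All statements about poles are meant coefficient by coefficient.

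Each fixed component $F$ has \emph{twisted} invariants, obtained by dividing its virtual classes by $e_T(R\pi_*\mathrm{ev}^*N_F)$, and a twisted pairing $(a,b)_F=\int_Fab/e_T(N_F)$. By the quantum Riemann--Roch theorem \cite{CG}, they are determined by the ordinary invariants of $F$ and the Chern classes of the weight subbundles of $N_F$. Let $*_F$ and $L_F(u_F)$ be the corresponding product and fundamental solution, at the bulk parameter $u_F\in H(F)\otimes\fm$. They satisfy \eqref{eq:ode}, and the coefficients of $L_F(u_F)^{\pm1}$ are polynomials in $1/z$. If $F$ is a point, $L_F(u_F)=e^{u_F/z}$.

\section{Fixed point data}\label{sec:data}

In this section and the next we are in the projective case.

\subsection{Isotropy submanifolds and homological data}

Let $r\in\Q^*$. The submanifold $M_r$ fixed by $e^{2\pi ir}\in T$ contains every fixed component $F$. The normal bundle of $F$ in $M_r$ is $N_{F,r}=N^+_{F,r}\oplus N^-_{F,r}$, where $N^\pm_{F,r}$ collects the weights $w$ for which $\pm rw$ is a positive integer. For $\gamma\in H(F)\otimes\K$, we denote by $\gamma^{(r)}$ the result of the substitution $\lambda\mapsto\lambda+rz$. Put
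\begin{equation}\label{eq:G}
G_{F,r}=\prod_j\frac{\prod_{0<k\le rw_j}(\rho_j+w_j\lambda+kz)}{\prod_{rw_j<k\le0}(\rho_j+w_j\lambda+kz)},\qquad
U_{F,r}=\frac{G_{F,r}}{e_T(N^+_{F,r})^{(r)}},
\end{equation}
with $k\in\Z$. A factor of $G_{F,r}$ fails to be invertible at $z=-\lambda/r$ only when $k=rw_j$, and these are exactly the factors removed in $U_{F,r}$. Hence $U_{F,r}$ is regular and invertible at $z=-\lambda/r$.

The function $r\Phi$ on $M_r$ is Morse--Bott and increases along $N^-_{F,r}$. It is equivariantly perfect \cite{Kir}, so Thom classes extend from its superlevel sets to $M_r$. We can thus choose linear maps $\theta^r_F\colon H(F)\to H_T(M_r)$ such that
\begin{equation}\label{eq:theta}
\theta^r_F(b)|_F=b\,e_T(N^-_{F,r}),\qquad
\theta^r_F(b)|_{F'}=0\quad\text{if }F'\ne F\text{ and }r\Phi(F')\ge r\Phi(F).
\end{equation}
When $N^+_{F,r}=0$ we take for $\theta^r_F$ the push-forward from $F$. Write $F'<_rF$ if $r\Phi(F')<r\Phi(F)$. For such a pair, we define a $\K(z)$--linear map $C^r_{FF'}\colon H(F')\otimes\K(z)\to H(F)\otimes\K(z)$ by requiring, for all $b\in H(F)$,
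\begin{equation}\label{eq:C}
\int_Fb\;U_{F,r}\;C^r_{FF'}(f)=-\int_{F'}\Big(\frac{\theta^r_F(b)|_{F'}}{e_T(N_{F',r})}\Big)^{(r)}G_{F',r}\;f.
\end{equation}
It vanishes unless $rw$ is a positive integer for some weight $w$ of $F$.

Suppose that the fixed points are isolated. The descending cell $W^r_p$ is a Bia\l ynicki-Birula cell of $M_r$. Its closure is smooth at $p$, with tangent space $N^+_{p,r}$, and its other fixed points $q$ satisfy $q<_rp$. So we may take for $\theta^r_p(1)$ the equivariant class $\theta$ of this closure, and \eqref{eq:C} becomes
\begin{equation}\label{eq:Cisolated}
C^r_{pq}=c^r_{pq}\,\frac{G_{q,r}}{G_{p,r}},\qquad
c^r_{pq}=-\frac{\theta|_q/e_T(T_qM_r)}{\theta|_p/e_T(T_pM_r)}\in\Q .
\end{equation}
For instance, $c^r_{pq}=1$ if the closure is a curve from $p$ to $q$.

\subsection{The sum over chains}

Given $u=(u_F)\in\bigoplus_FH(F)\otimes\fm$, we define an operator $\cC_u$ on $\bigoplus_FH(F)\otimes\cO_{\K(z)}$ by
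\begin{equation}\label{eq:operator}
(\cC_uf)_F=\sum_{r\in\Q^*}\ \sum_{F'<_rF}t^{-r(\Phi(F)-\Phi(F'))}\,
\Prin_r\Big[L_F(u_F)^{-1}\,C^r_{FF'}\,L_{F'}(u_{F'})\,f_{F'}\Big],
\end{equation}
where $\Prin_r$ is the principal part in $z$ at $z=-\lambda/r$. The numbers $r(\Phi(F)-\Phi(F'))$ which occur are positive, and finitely many terms have this number below any given bound. Therefore \eqref{eq:operator} converges, and so does
\[
R_u=1+\cC_u+\cC_u^2+\cdots.
\]
For isolated fixed points, \eqref{eq:Cisolated} shows that $(R_u1)_p$ is the series \eqref{eq:chains}.

\begin{lemm}\label{lemm:u}
There is a unique $u\in\bigoplus_FH(F)\otimes\fm$ such that, for all $F$,
\begin{equation}\label{eq:u}
\tau|_F=u_F+\lim_{z\to\infty}z\big((R_u1)_F-1\big).
\end{equation}
\end{lemm}

\begin{proof}
The limit is a power series in $u$, each term of which carries a negative power of $t$. Hence \eqref{eq:u} is solved, uniquely, by successive substitution.
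\end{proof}

\section{Seidel morphism in the projective case}\label{sec:projective}

\subsection{The formula}

We first recall the intertwining property of the shift operator, applied to the class $1$ and written in our normalization.

\begin{theo}[{\cite[Theorem 3.14]{IriShift}}, after \cite{OP,BMO}]\label{theo:shift}
There is a series $\mathbb S$ with coefficients in $H_T(M)[z]$ such that $\mathbb S|_{z=0}=S$ and, for all $F$,
\begin{equation}\label{eq:shift}
(L\mathbb S)|_F=t^{\Phi(F)}\,\big(G_{F,1}\cdot(L1)|_F\big)\big|_{\lambda\mapsto\lambda-z}.
\end{equation}
\end{theo}

The problem is thus to find $L$. From now on $u$ denotes the solution of \eqref{eq:u}.

\begin{theo}\label{theo:main}
For every algebraic $\C^*$--action on a smooth projective variety $M$, every $\alpha\in H_T(M)$, and every fixed component $F$,
\[
(L\alpha)|_F=L_F(u_F)\,(R_u\alpha)_F .
\]
\end{theo}

For $X=\sum_iX^i\phi_i$ we write $\partial_X=\sum_iX^i\partial_i$. Derivatives in $\lambda$ are taken with $t$ and the $\tau^i$ fixed.

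\begin{theo}\label{theo:seidel}
Under the same assumptions:
\begin{enumerate}
\item The map $X\mapsto(\partial_Xu_F)_F$ is an isomorphism of algebras from $\cA\otimes\cO_\K$ to the product of the algebras $(H(F)\otimes\cO_\K,*_F)$ taken at the points $u_F$.
\item The Seidel element $S$ is obtained by applying $L^{-1}$ to the right-hand side of \eqref{eq:shift} and setting $z=0$, where $L$ is given by Theorem \ref{theo:main}.
\item If the fixed points are isolated, the classes $\partial\tau/\partial u_p$ form a basis of orthogonal idempotents, and
\[
S=\sum_p\ t^{\Phi(p)}\ \prod_j\big(w_j(p)\lambda\big)^{w_j(p)}\ \exp\Big(-\frac{\partial u_p}{\partial\lambda}\Big)\ \frac{\partial\tau}{\partial u_p}.
\]
\end{enumerate}
\end{theo}

We derive Theorem \ref{theo:seidel} first. The rest of the section proves Theorem \ref{theo:main}.

\begin{proof}[Proof of Theorem \ref{theo:seidel}]
(1) Insert Theorem \ref{theo:main} in the differential equation \eqref{eq:ode} and use the same equation for $L_F$. This gives
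\[
(\partial_iu_F)*_F(R_u\alpha)_F+z\,\partial_i(R_u\alpha)_F=\big(R_u(\phi_i*\alpha)\big)_F .
\]
By construction $R_u\alpha$ is regular at $z=0$. Call $R^0\alpha$ its value there. Then
\begin{equation}\label{eq:R0}
\big(R^0(X*Y)\big)_F=(\partial_Xu_F)*_F(R^0Y)_F
\end{equation}
for all $X$ and $Y$. Applying this to $(X*Y)*1=X*(Y*1)$, and using that $R^01\equiv1$ modulo $\fm$ is a unit, we get $\partial_{X*Y}u_F=\partial_Xu_F*_F\partial_Yu_F$. Modulo $\fm$ our map is the restriction to the fixed locus, so it is an isomorphism.

(2) The operator $L$ is invertible because its constant term is the identity, so this follows from Theorem \ref{theo:shift}.

(3) The first assertion follows from (1). At a fixed point $p$, equation \eqref{eq:shift} reads
\[
(R_u\mathbb S)_p=t^{\Phi(p)}\exp\Big(\frac{u_p(\lambda-z)-u_p(\lambda)}z\Big)\,\big(G_{p,1}\,(R_u1)_p\big)\big|_{\lambda\mapsto\lambda-z},
\]
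where on the left the map $\alpha\mapsto R_u\alpha$ is extended linearly in $z$. Every factor is regular at $z=0$, and $G_{p,1}|_{z=0}=\prod_j(w_j\lambda)^{w_j}$. Setting $z=0$ and using \eqref{eq:R0} with $X=S$, $Y=1$, we find
\[
\partial_Su_p=t^{\Phi(p)}\prod_j(w_j\lambda)^{w_j}\exp(-\partial u_p/\partial\lambda).
\]
These are the coordinates of $S$ in the basis $\partial\tau/\partial u_p$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}\label{sec:proofmain}

A rational function which is bounded at infinity is determined by its value there and its principal parts. The poles away from $z=0$ are controlled by the following statement.

\begin{theo}\label{theo:poles}
Let $r\in\Q^*$, $\alpha\in H_T(M)$, and $\theta\in H_T(M_r)$. Then
\begin{equation}\label{eq:poles}
\sum_F\ t^{r\Phi(F)}\int_F\Big(\frac{\theta|_F}{e_T(N_{F,r})}\Big)^{(r)}G_{F,r}\;(L\alpha)|_F
\end{equation}
has no pole at $z=-\lambda/r$.
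\end{theo}

This is proved in Section \ref{sec:proofpoles}. For the pole at $z=0$, Proposition \ref{prop:vertex} below provides $v_F\in H(F)\otimes\fm$, independent of $\alpha$, such that
\[
f_F=L_F(v_F)^{-1}\big((L\alpha)|_F\big)
\]
is regular at $z=0$. We grant these two results and prove Theorem \ref{theo:main}.

Fix $F$ and $r$. Apply Theorem \ref{theo:poles} to $\theta=\theta^r_F(b)$ and divide by $t^{r\Phi(F)}$. By \eqref{eq:theta}, only $F$ and the components $F'<_rF$ contribute. By \eqref{eq:C}, the result is $\int_Fb\,U_{F,r}\,\Delta$, where
\begin{equation}\label{eq:recursion}
\Delta=(L\alpha)|_F-\sum_{F'<_rF}t^{-r(\Phi(F)-\Phi(F'))}\,C^r_{FF'}\big((L\alpha)|_{F'}\big).
\end{equation}
Since $b$ is arbitrary and $U_{F,r}$ is invertible at $z=-\lambda/r$, the class $\Delta$ is regular there. So is $L_F(v_F)^{-1}\Delta$. This says that $\Prin_rf_F$ is the term of index $r$ in $(\cC_vf)_F$.

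Now $f_F$ has no poles other than the points $-\lambda/r$, and it tends to $\alpha|_F$ at infinity. Its partial fraction decomposition is therefore $f=\alpha+\cC_vf$, whence $f=R_v\alpha$.

Finally, take $\alpha=1$ and compare the coefficients of $1/z$ at infinity in $(L1)|_F=L_F(v_F)(R_v1)_F$, using \eqref{eq:ode}. This shows that $v$ solves \eqref{eq:u}, so $v=u$ by Lemma \ref{lemm:u}.\qed

\subsection{An intermediate result}

The next proposition is due to Givental \cite{Giv98} and Brown \cite{Brown}, see also \cite{FL}. We recall the argument to make clear that it needs no assumption on the orbits.

\begin{prop}\label{prop:vertex}
For each $F$ there is $v_F\in H(F)\otimes\fm$ such that $L_F(v_F)^{-1}((L\alpha)|_F)$ is regular at $z=0$ for all $\alpha$.
\end{prop}

\begin{proof}
Let $b\in H(F)$, and let $\beta$ be the localized class equal to $b$ on $F$ and to zero on the other fixed components. Compute \eqref{eq:L} by virtual localization. Say that a fixed stable map is \emph{of the first kind} if the marked point carrying $\beta$ lies on a component which is not mapped into $F$. Then $\psi$ has non-zero weight, so the contribution is regular at $z=0$.

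Define $g_\alpha(z)$ by letting $(g_\alpha,b)_F$ be $(\alpha|_F,b)_F$ plus the contributions of the first kind to $\dl\alpha,\beta/(z-\psi)\dr$. Define $g(z)$ in the same way from $(\tau|_F,b)_F$ and $\dl\beta/(z-\psi)\dr$. We regard both as power series in $z$.

For any other fixed map, let $C_0$ be the maximal connected subcurve which contains the marked point and is mapped into $F$. The branches attached to $C_0$ are maps of the first kind, and the smoothings of the attaching nodes have non-zero weight. The fixed locus and its virtual class thus split along these nodes. Each node gives a factor $1/(-\psi-\psi')$, where $\psi$ belongs to $C_0$ and $\psi'$ to the branch. Summing over the branches,
\[
\big((L\alpha)|_F,b\big)_F=(g_\alpha(z),b)_F+\sum_{d,n}\frac{t^{-\omega(d)}}{n!}
\Big\langle g_\alpha(-\psi),g(-\psi),\dots,g(-\psi),\frac b{z-\psi}\Big\rangle^{F,\mathrm{twisted}}_{0,n+2,d}.
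\]
In other words, the Laurent expansion of $(L\alpha)|_F$ at $z=0$ is tangent to the Lagrangian cone of the twisted theory of $F$, at the point determined by $g$. By \cite[Appendix 2]{CG}, this tangent space consists of the images of power series in $z$ under $L_F(v_F)$, for some $v_F$ depending only on $g$. The coefficients of $g$ lie in $\fm$, and so does $v_F$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:poles}}\label{sec:proofpoles}

Write $r=a/m$ in lowest terms, with $m\ge1$. We realize each coefficient of \eqref{eq:poles} as an integral over a compact space of sections.

\textbf{Step 1. Fractional clutching.}
Let $\C^*$ act on $M\times(\C^2\setminus0)$ by
\[
g\cdot(x,\zeta_0,\zeta_1)=(g^{-a}x,\,g\zeta_0,\,g^m\zeta_1),
\]
and let $E$ be the quotient stack. It is a smooth Deligne--Mumford stack with projective coarse space, fibered with fiber $M$ over the weighted projective line $\cP=\mathbb P(1,m)$. Put $0=[1:0]$ and $\infty=[0:1]$. Over $\cP\setminus\infty$ we have $E=M\times\C$, and over $\cP\setminus0$ we have $E=[(M\times\C)/\Z_m]$.

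The torus $\widehat T=(\C^*)^2$ acts on $E$ by
\[
(g_1,g_2)\cdot[x,\zeta_0,\zeta_1]=[g_1x,\zeta_0,g_2^m\zeta_1]=[g_1g_2^ax,\,g_2^{-1}\zeta_0,\,\zeta_1].
\]
Let $\lambda$ and $z/m$ be the equivariant parameters of $g_1$ and $g_2$. Then $T_0\cP$ has weight $z$. The torus acts on $M$ through the character $\lambda$ in the chart around $0$, and through the character $\varepsilon=\lambda+rz$ in the chart around $\infty$. Let $T_r\cong\C^*$ be the kernel of the latter, given by $g_1g_2^a=1$.

The class $\tilde\omega$ induces a class on $E$, which we use to measure areas. The constant section through a point of $F$ has normal bundle $\bigoplus_j\cO_\cP(-aw_j)$ in the directions normal to $F$, and has area $-r\Phi(F)$.

\textbf{Step 2. A compact space of sections.}
Fix $\kappa\in\R$ and $n\ge0$. Let $\Mbar$ be the proper stack \cite{AGV} of genus zero twisted stable maps $C\to E$ of degree one over $\cP$ and of area $\kappa$. We take $n+1$ ordinary marked points and, if $m>1$, one more marked point with isotropy $\Z_m$. Let $\cU\subset\Mbar$ be the open substack where $C\to\cP$ is an isomorphism over a neighborhood of $\infty$ and no ordinary marked point lies over $\infty$.

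Near $\infty$, an element of $\cU$ is a germ $x\colon(\C,0)\to M$ with $x(g\zeta)=g^{-a}x(\zeta)$ for $g\in\Z_m$. Hence $x(0)\in M_r$. This defines a morphism
\[
\mathrm{ev}_\infty\colon\cU\to M_r,
\]
which is equivariant with respect to the character $\varepsilon\colon\widehat T\to T$.

Let $\cZ$ be the fixed locus of $T_r$ in $\cU$. Since $T_r$ acts on $\cP$ with only two fixed points, the vertical components and the ordinary marked points of an element of $\cZ$ all lie over $0$. Since $T_r$ acts trivially on $M$ in the chart around $\infty$, the germ $x$ is constant.

We claim that $\cZ$ is closed in $\Mbar$, hence proper. Consider a one-parameter family in $\cZ$ and its limit in $\Mbar$. The constants $x$ converge, because $M_r$ is proper. So over $\cP\setminus0$ the limit map has its image in a constant section. Exactly one component covers this section, and any other component over $\cP\setminus0$ is contracted. The ordinary marked points stay over $0$. A tree of such contracted components would thus have a leaf with at most two special points, contradicting stability. So there is no such component, and the limit lies in $\cZ$.

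\textbf{Step 3. An integral without pole.}
Being open and closed in the fixed locus of $T_r$ in $\Mbar$, the stack $\cZ$ has a $\widehat T$--equivariant virtual class and a virtual normal bundle $N^{\mathrm{vir}}$. Let $\iota\colon M\to E$ be the fiber over $0$, and put
\[
I_{\kappa,n}=\int_{[\cZ]^{\mathrm{vir}}}
\frac{\mathrm{ev}_\infty^*\theta\cdot\mathrm{ev}_0^*(\iota_*\alpha)\cdot\prod_{i=1}^n\mathrm{ev}_i^*(\iota_*\tau/z)}{e_{\widehat T}(N^{\mathrm{vir}})},
\]
where $\mathrm{ev}_0,\dots,\mathrm{ev}_n$ are the evaluations at the ordinary marked points.

The virtual bundle $N^{\mathrm{vir}}$ is a difference of bundles on which $T_r$ has non-zero weights. Modulo $\varepsilon$, the Euler class of such a bundle is, on each component of $\cZ$, a non-zero multiple of a power of $z$ plus a nilpotent class. It is therefore invertible over the local ring $\Q[\lambda,z]_{(\varepsilon)}$. As $\cZ$ is proper, the coefficients of $I_{\kappa,n}$ lie in this local ring. In other words, they have no pole at $z=-\lambda/r$.

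\textbf{Step 4. Localization.}
We evaluate $I_{\kappa,n}$ by virtual localization for the whole torus $\widehat T$, see \cite{GP} and, for orbifold targets, \cite{Liu}. The virtual normal bundle in $\cZ$ of a $\widehat T$--fixed component adds up with $N^{\mathrm{vir}}$ to its virtual normal bundle in $\Mbar$. So $I_{\kappa,n}$ is the sum of the usual contributions of those $\widehat T$--fixed components of $\Mbar$ which lie in $\cU$.

A point of such a component is the constant section through some $x\in F$, attached over $0$ to a $T$--fixed stable map $C'\to M$ of class $d$, where
\[
\kappa=\omega(d)-r\Phi(F).
\]
The curve $C'$ carries the $n+1$ marked points and the attaching point, which is sent to $x$. Assume first that $(d,n)\ne(0,0)$. By the normalization sequence at the node, the virtual tangent space of $\Mbar$ is that of $\Mbar_{0,n+2}(M,d)$ plus the following terms, none of which has a fixed part.
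\begin{enumerate}
\item The motion of the node along $\cP$ and its smoothing, with Euler class $z(z-\psi)$.
\item The virtual bundle $V_F-N_F$, where $V_F=\bigoplus_wN_{F,w}\otimes R\Gamma(\cP,\cO_\cP(-aw))$ and $N_{F,w}\subset N_F$ is the subbundle of weight $w$. Indeed the constant section contributes $T_xF+V_F$ and the matching condition at the node subtracts $T_xM$.
\end{enumerate}

The cohomology of $\cO_\cP(-aw)$ is spanned by the monomials $\zeta_0^{\,l}\zeta_1^{-k}$ with $l=mk-aw$. Both exponents are non-negative for $H^0$, which means $rw\le k\le0$. Both are negative for $H^1$, which means $0<k<rw$. For $w=w_j$, such a monomial gives the Chern root $\rho_j+w_j\lambda+kz$. Comparing with \eqref{eq:G},
\[
\frac1{e_{\widehat T}(V_F)}=\prod_j\frac{\prod_{0<k<rw_j}(\rho_j+w_j\lambda+kz)}{\prod_{rw_j\le k\le0}(\rho_j+w_j\lambda+kz)}
=\frac{G_{F,r}}{e_T(N_{F,r})^{(r)}}.
\]

The insertions restrict to $(\theta|_F)^{(r)}$, to $z\alpha$, and to $n$ copies of $\tau$. The factor $z$ cancels the one in (1). The factor $e_T(N_F)$ from (2) turns a class on $F$ into its push-forward $i_{F*}$ to $M$. By virtual localization on $\Mbar_{0,n+2}(M,d)$, read backwards, the total contribution of $(F,d)$ is
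\[
\Big\langle\alpha,\tau,\dots,\tau,\frac{i_{F*}\gamma_F}{z-\psi}\Big\rangle_{0,n+2,d},
\qquad\text{where }\gamma_F=\Big(\frac{\theta|_F}{e_T(N_{F,r})}\Big)^{(r)}G_{F,r}.
\]
If $(d,n)=(0,0)$, the curve $C'$ is absent and the marked point sits on the section. The fixed component is then $F$, the Euler class of its virtual normal bundle is $z\,e_{\widehat T}(V_F)$, and it contributes $\int_F\alpha\gamma_F$. In view of \eqref{eq:L},
\[
\sum_{\kappa,n}\frac{t^{-\kappa}}{n!}\,I_{\kappa,n}=\sum_Ft^{r\Phi(F)}\int_F\gamma_F\,(L\alpha)|_F .
\]
The right-hand side is \eqref{eq:poles}, and Step 3 concludes the proof.\qed

\section{Seidel morphism in the symplectic case}\label{sec:symplectic}

We return to an arbitrary closed connected symplectic manifold with a Hamiltonian circle action. From Gromov--Witten theory we now use only Proposition \ref{prop:axioms}.

\subsection{The splitting theorem}

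Let $\Pi$ be the algebraically closed Novikov field of series $\sum_ka_kt^{-\kappa_k}$ with $a_k\in\C$ and $\kappa_k\to+\infty$. We call a bulk parameter $\sum_it^{-\kappa_i}\phi_i$ \emph{generic} if the $\kappa_i$ are positive and linearly independent over $\Q$ modulo the span of $\mathcal G$. The substitution $\tau^i=t^{-\kappa_i}$ then embeds $\cO_\Q$ in $\Pi$, and the corresponding even quantum cohomology is $(\cA/\lambda\cA)\otimes_{\cO_\Q}\Pi$.

\begin{theo}\label{theo:split}
For a generic bulk parameter, the even quantum cohomology of $M$ is a product of $\Pi$--algebras $A_F$, indexed by the fixed components $F$, with $\dim A_F=\dim H(F)$. In particular it is semisimple if the fixed points are isolated.
\end{theo}

This rests on the fact that the equivariant ring is a base change of the ordinary one. Note that $\cO_{\Q[\lambda]}\subset\cO_\Q[[\lambda]]$.

\begin{theo}\label{theo:basechange}
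There are a field $\F\supset\cO_\Q$, a ring morphism $\vartheta\colon\F\to\F[[\lambda]]$ equal to the identity modulo $\lambda$, and an isomorphism of $\F[[\lambda]]$--algebras
\[
\cA\otimes_{\cO_{\Q[\lambda]}}\F[[\lambda]]\ \cong\ (\cA/\lambda\cA)\otimes_{\cO_\Q,\vartheta}\F[[\lambda]].
\]
\end{theo}

\begin{proof}[Proof of Theorem \ref{theo:split}]
Call \emph{type} of a finite-dimensional commutative algebra over a field the list of the dimensions of its local factors over an algebraic closure. It is unchanged by field extension. By Theorem \ref{theo:basechange}, tensored with $\F((\lambda))$, the type of $\cA/\lambda\cA$ over $\Frac\cO_\Q$ equals the type of $\cA$ over $\Frac\cO_{\Q[\lambda]}$. The former can be computed over $\Pi$, and the latter over $\Frac\cO_\K$.

Modulo $\fm$, the algebra $\cA\otimes\cO_\K$ is the product of the classical rings $H(F)\otimes\K$. As $\cO_\K$ is complete, the corresponding idempotents lift, so $\cA\otimes\cO_\K$ is a product of algebras of ranks $\dim H(F)$. Hence the local factors of $(\cA/\lambda\cA)\otimes\Pi$ can be grouped into algebras of these dimensions.
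\end{proof}

\subsection{Two identities}

We regard an element $X=\sum X^i\phi_i$ of $\cA$ as the vector field $\partial_X$. Derivatives act on coordinates in the basis $(\phi_i)$, and $[X,Y]=\partial_XY-\partial_YX$. Differentiating the structure constants of $*$ gives the tensors
\[
\Psi(X,Y,Z)=(\partial_X*)(Y,Z),\qquad B(Y,Z)=(\partial_\lambda*)(Y,Z).
\]
Since $(\Psi(X,Y,Z),\cdot)=\dl X,Y,Z,\cdot\dr$, the tensor $\Psi$ is symmetric. The Lie derivative of the product along $X$ is
\begin{align*}
\Lie_X(Y,Z)&=[X,Y*Z]-[X,Y]*Z-Y*[X,Z]\\
&=\Psi(X,Y,Z)-\partial_{Y*Z}X+(\partial_YX)*Z+Y*\partial_ZX .
\end{align*}
The first identity is due to Hertling and Manin \cite{HM}. Its proof is valid over any extension of the coefficients to which the $\partial_i$ extend.

\begin{lemm}\label{lemm:HM}
$\Lie_{X*X'}=X*\Lie_{X'}+X'*\Lie_X$.
\end{lemm}

\begin{proof}
Evaluated on $(Y,Z)$, the difference of the two sides is
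\begin{multline*}
\big(\Psi(Y,X*X',Z)+\Psi(Y,X,X')*Z-X*\Psi(Y,X',Z)\big)\\
-\big(\Psi(X,Y*Z,X')+\Psi(X,Y,Z)*X'-Y*\Psi(X,Z,X')\big).
\end{multline*}
Differentiating the associativity relation along $Y$ and along $X$ shows that both parentheses equal $\Psi(X,Y,X'*Z)$.
\end{proof}

The second identity is a first order form of the commutation between the shift operator and the quantum connection. We derive it from associativity in $M_\Lambda$.

\begin{lemm}\label{lemm:seidelLie}
$\Lie_S=-S*B$.
\end{lemm}

\begin{proof}
Write operators on $H_T(M_\Lambda)$ as block matrices in the basis $(\hat\phi_i;h\hat\phi_i)$. Let $A_i$ be the matrix of $\phi_i*$, and define $P=(P_{kl})$ by $\int_{M_\Lambda}(P\xi)\eta=\dl\xi,\eta\dr_{\mathrm{sec}}$. By Proposition \ref{prop:axioms}, modulo $y^2$ the operators of quantum multiplication by $h$ and by $\hat\phi_i$ are
\[
\begin{pmatrix}0&0\\1&0\end{pmatrix}+yP
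\qquad\text{and}\qquad
\begin{pmatrix}A_i&0\\-\partial_\lambda A_i&A_i\end{pmatrix}+y\,\partial_iP .
\]
They commute. The upper blocks of the coefficient of $y$ in their commutator give
\[
[P_{12},A_i]=0,\qquad\partial_iP_{12}=-P_{12}\,\partial_\lambda A_i+[P_{11},A_i].
\]
We have $(P_{12}1,\alpha)=\dl h,h\hat\alpha\dr_{\mathrm{sec}}=(S,\alpha)$, so the first relation shows that $P_{12}$ is multiplication by $S$. Applied to $\phi_j$, the second one becomes
\begin{equation}\label{eq:block}
\Psi(S,\phi_i,\phi_j)+(\partial_iS)*\phi_j=-S*B(\phi_i,\phi_j)+P_{11}(\phi_i*\phi_j)-\phi_i*P_{11}\phi_j .
\end{equation}
For $j=0$ the terms in $\Psi$ and $B$ vanish, and by linearity we get $P_{11}Y=\partial_YS+Y*P_{11}1$ for all $Y$. The last two terms of \eqref{eq:block} are therefore equal to $\partial_{\phi_i*\phi_j}S-\phi_i*\partial_jS$. This is the required identity on $(\phi_i,\phi_j)$.
\end{proof}

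\subsection{Proof of Theorem \ref{theo:basechange}}

\textbf{Step 1. A logarithm of $S$.}
Multiplying $S$ by a power of $t$, we may assume $S\in\cA$. The determinant of multiplication by $S|_{\lambda=0}$ is non-zero, since it is non-zero at $\tau=0$ by Proposition \ref{prop:axioms}. So the eigenvalues $s_k$ of this operator are non-zero elements of an algebraic closure of $\Frac\cO_\Q$. The derivations $\partial_i$ extend to this closure. Let $\F$ be the field obtained from it by adjoining indeterminates $\ell_k$, with $\partial_i\ell_k=\partial_is_k/s_k$.

Put $\cB=\cA\otimes\F[[\lambda]]$. The generalized eigenspaces of $S$ in $\cB/\lambda\cB$ define idempotents, which lift to orthogonal idempotents $e_k\in\cB$ with sum $1$. Then $S=(\sum_ks_ke_k)*(1+\nu)$, where $\nu$ is nilpotent modulo $\lambda$. We set
\[
X=\sum_k\ell_ke_k+\log(1+\nu)\in\cB,
\]
the series being $\lambda$--adically convergent.

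By Lemma \ref{lemm:HM}, the map $Y\mapsto\Lie_Y$ is a derivation, and it is $\lambda$--adically continuous. Hence it vanishes on idempotents and sends $\log(1+\nu)$ to $(1+\nu)^{-1}*\Lie_{1+\nu}$. For $f\in\F$, the tensor $\Lie_{f\cdot1}$ depends linearly on the derivatives $\partial_if$, so $\Lie_{\ell_k\cdot1}=s_k^{-1}\Lie_{s_k\cdot1}$. Altogether $\Lie_X=S^{-1}*\Lie_S$, and Lemma \ref{lemm:seidelLie} gives
\begin{equation}\label{eq:flow}
B+\Lie_X=0 .
\end{equation}

\textbf{Step 2. The flow of $\partial_\lambda+X$.}
Equation \eqref{eq:flow} says exactly that $D=\partial_\lambda+[X,\cdot\,]$ is a derivation of $(\cB,*)$. It lies over the derivation $\delta=\partial_\lambda+\partial_X$ of $\F[[\lambda]]$, and $\delta\lambda=1$. By the Leibniz rule, the Taylor series
\[
\Theta=\sum_{n\ge0}\frac{(-\lambda)^n}{n!}D^n,\qquad\vartheta=\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\delta^n
\]
are ring endomorphisms of $\cB$ and $\F[[\lambda]]$, with $\Theta(fY)=\vartheta(f)\Theta(Y)$. Both are the identity modulo $\lambda$, and $\vartheta(\lambda)=0$. Thus $\Theta$ induces a morphism of $\F[[\lambda]]$--algebras
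\[
(\cB/\lambda\cB)\otimes_{\F,\vartheta}\F[[\lambda]]\longrightarrow\cB .
\]
Both sides are free of finite rank and the morphism is the identity modulo $\lambda$, so it is an isomorphism.\qed

\section{Applications and explicit examples}\label{sec:applications}

\subsection{Consequences of the two theorems}

\begin{coro}
In the projective case, $S(\Lambda)$ and the even part of the big quantum cohomology of $M$ are determined by:
\begin{enumerate}
\item the rings $H(F)$ with their genus zero Gromov--Witten invariants,
\item the classes $\tilde\omega|_F$, the weights, and the Chern classes of the weight subbundles of $N_F$,
\item the images of the finitely many restriction maps $H_T(M_r)\to\bigoplus_FH(F)[\lambda]$.
\end{enumerate}
\end{coro}

\begin{proof}
Items (1) and (2) determine $L_F$, as recalled in Section \ref{sec:algebraic}. Items (2) and (3) suffice to choose classes satisfying \eqref{eq:theta} and to compute \eqref{eq:C}. Now apply Theorem \ref{theo:seidel}.
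\end{proof}

\begin{coro}\label{coro:qm}
If a closed connected symplectic manifold has a Hamiltonian circle action with at least one isolated fixed point, then the universal cover of its Hamiltonian group carries a Calabi quasimorphism.
\end{coro}

\begin{proof}
By Theorem \ref{theo:split}, the even part of some bulk-deformed quantum cohomology has a factor $\Pi e\cong\Pi$. Products of odd classes are nilpotent, so they vanish in this factor. Since the Poincar\'e pairing is non-degenerate, $e$ annihilates the odd part, and $\Pi e$ is a factor of the whole ring. Usher \cite{Usher} and Fukaya, Oh, Ohta, and Ono \cite{FOOO} associate a Calabi quasimorphism to any field factor of a bulk-deformed quantum cohomology.
\end{proof}

\subsection{Toric examples}

Suppose that a torus acts on a projective manifold with finitely many fixed points. Any loop in it is homotopic to a product of two circle actions with isolated fixed points. Since Seidel's map is a morphism, Theorem \ref{theo:seidel}(3) computes it on the whole fundamental group of the torus. This covers the flag manifolds and all toric manifolds, and in particular the actions studied in \cite{AL}.

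Take for instance $\C\mathbb P^1$, with weight $1$ at the maximum $p$ and $-1$ at the minimum $q$, and put $Q=t^{-\omega(\C\mathbb P^1)}$. Then $G_{p,1}=\lambda+z$ and $G_{q,1}=-1/\lambda$. At $\tau=0$ we find
\[
R_p=1-\frac{Q}{\lambda(\lambda+z)}+O(Q^2),\qquad u_p=\frac Q\lambda+O(Q^2).
\]
The eigenvalue of $t^{-\Phi(p)}S$ attached to $p$ is thus $\lambda+Q/\lambda+O(Q^2)$. This agrees with $S=[p]\,t^{\Phi(p)}$ and the relation $[p]*([p]-\lambda)=Q$.

\subsection{A non-toric example}

The Mukai--Umemura threefold has a $\C^*$--action with four fixed points $p_0,\dots,p_3$, whose weights are \cite{McD09}
\[
(1,2,3),\qquad(-1,1,5),\qquad(-5,-1,1),\qquad(-3,-2,-1).
\]
We take $[\omega]=c_1$, so that $\Phi$ has the values $6,5,-5,-6$. Set $\tau=0$ and, by homogeneity, $\lambda=1$. Write $L1=1+J_1t^{-1}+J_2t^{-2}+\cdots$. By \eqref{eq:ode}, $J_d=O(z^{-2})$ at infinity. The coefficient of $z^{-2}$ is the class swept out by the rational curves of degree $d$. We compute it from the regularity of \eqref{eq:recursion}.

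Four terms are needed. The cell $W^1_{p_0}$ is open, so $c^1_{p_0p_1}=-6/(-5)$. For $r=-1,-2$ the cell at $p_1$ is a curve ending at $p_0$. For $r=1/5$ it lies in the sphere with isotropy $\Z_5$, which ends at $p_2$. Formula \eqref{eq:Cisolated} gives:
\[
\begin{array}{c|c|c|c|c}
(p,q)&r&c^r_{pq}&\text{power of }t&\Prin_rC^r_{pq}\\\hline
(p_0,p_1)&1&6/5&t^{-1}&-12/(z+1)\\
(p_1,p_0)&-1&1&t^{-1}&10/(z-1)\\
(p_1,p_0)&-2&1&t^{-2}&-210/(z-\tfrac12)\\
(p_1,p_2)&1/5&1&t^{-2}&-1/(5(z+5))
\end{array}
\]
In degree one the pole at $z=0$ is simple, so
\[
J_1|_{p_0}=\frac{12}z-\frac{12}{z+1},\qquad J_1|_{p_1}=\frac{10}{z-1}-\frac{10}z .
\]
The coefficients of $z^{-2}$ are $12$ and $10$. A class of degree two is determined by its values at $p_0$ and $p_1$, so the lines sweep out the class $2c_1$.

In degree two, the factor $e^{u_{p_1}/z}$, with $u_{p_1}=-10t^{-1}+\cdots$, produces the double pole $50/z^2$. Since $J_1|_{p_0}$ equals $6$ at $z=1$,
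\[
J_2|_{p_1}=\frac{50}{z^2}+\frac{\mathrm{const}}z+\frac{60}{z-1}-\frac{210}{z-\frac12}-\frac1{5(z+5)} .
\]
The coefficient of $z^{-2}$ at infinity is $50+60-105+1=6$, which is the number of conics through a general point. Both values agree with the classical ones for prime Fano threefolds of degree $22$, see \cite{IP}. The last summand comes from the fractional value $r=1/5$, which the shift operators do not see.

\end{document}
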